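\documentclass[12pt,reqno]{amsart}

\usepackage{a4}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\im}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\Mper}{\mathcal M}
\newcommand{\Ann}{\mathcal A}
\newcommand{\Ell}{\mathcal E}
\newcommand{\norm}[1]{\|{#1}\|}
\newcommand{\iprod}[2]{\langle{#1},{#2}\rangle}

\begin{document}

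\title[Generically infinitely many spectral gaps]
{Periodic Surfaces with Generically Infinitely Many Spectral Gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  The generalized Bethe--Sommerfeld conjecture predicts that the Laplacian on a periodic manifold of dimension at least two has only finitely many spectral gaps. We show that on $\Z$-periodic surfaces the opposite behaviour is generic in large open sets of metrics. Among the metrics for which a simple elliptic closed geodesic separates the period cells, a $C^\infty$-generic one has infinitely many gaps. In particular, so does a generic smooth periodic metric close to that of a straight cylinder. The gaps are created by resonance with states localised near a closed geodesic.
\end{abstract}

\maketitle

\section{Introduction}

The spectrum of a periodic elliptic operator consists of bands. The bounded components of its complement in $\R$ are called \emph{gaps}. For Schr\"odinger operators, their number depends strongly on the dimension. On the line, a generic smooth periodic potential produces infinitely many gaps~\cite{simon}. On $\R^d$ with $d\ge2$ there are only finitely many. This is the Bethe--Sommerfeld conjecture, proved for all smooth periodic potentials by Parnovski~\cite{parnovski}; see~\cite{kuchment} for its history.

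Post~\cite{post} constructed periodic manifolds whose Laplacian has at least $N$ gaps, for any given $N$. He expressed the expectation that the number of gaps is always finite in dimension $d\ge2$, which is the \emph{generalized Bethe--Sommerfeld conjecture}. Schoen and Tran~\cite{schoen-tran} raised the same question. Post also asked which geometric properties cause gaps. He suggested thin junctions and, following Green~\cite{green}, large curvature.

A conjecture of this kind could fail for some specially built metrics and still describe the typical one. We show that for surfaces with one period it fails \emph{generically} in the smooth topology, in open sets of metrics which come arbitrarily close to the flat cylinder. Neither thin junctions nor large curvature are needed. One stable closed geodesic is enough.

\subsection*{Basic ideas and results}
Let $M$ be a closed, connected, oriented surface, and let $\Sigma\subset M$ be a simple closed curve which does not disconnect $M$. Cutting $M$ along $\Sigma$ gives a period cell, and $\Z$ copies of this cell, joined in a row, form a periodic surface $\Mper$. As a covering of $M$, it depends only on the homology class of $\Sigma$. For a metric $g$ on $M$, let $\Delta_g\ge0$ be the Laplacian of the lifted metric in $L_2(\Mper)$.

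A closed geodesic is \emph{elliptic} if its linearised Poincar\'e map has trace in $(-2,2)$. Let $\Ell$ be the set of smooth metrics on $M$ which have a simple elliptic closed geodesic homologous to $\Sigma$. This set is $C^2$-open, and it is $C^1$-dense among all metrics (Remark~\ref{rem:c1}).

\begin{theorem}\label{thm:generic}
  The metrics $g\in\Ell$ for which $\Delta_g$ has infinitely many spectral gaps form a dense $G_\delta$ subset of $\Ell$ in the $C^\infty$ topology. The same holds within each conformal class.
\end{theorem}

The orientable $\Z$-periodic surfaces of~\cite[Section~3]{post} lie in the $C^\infty$-closure of $\Ell$, since they contain a flat cylinder around $\Sigma$. Near a flat metric, no hypothesis on geodesics is required.

\begin{theorem}\label{thm:flat}
  Let $g_0$ be a flat metric on the torus $M$, so that $\Mper$ is a straight cylinder. Then $g_0$ has a $C^2$-neighbourhood in which the smooth metrics with infinitely many spectral gaps form a dense $G_\delta$ set for the $C^\infty$ topology. The same holds within each conformal class.
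\end{theorem}

For example, $-a^{-1}(\partial_x^2+\partial_y^2)$ on $\R\times(\R/\Z)$ has infinitely many gaps for a generic smooth function $a$ which is close to $1$ and has period $1$ in $x$. Both theorems follow from the fact that \emph{every} high energy can be moved into a gap.

\begin{theorem}\label{thm:energy}
  Let $g\in\Ell$, $r\in\N$ and $\delta>0$. For each sufficiently large $\lambda$ there is a real function $W\in C^\infty(M)$ with $\norm W_{C^r}<\delta$ and $\lambda\notin\spec\Delta_{(1+W)g}$.
\end{theorem}

At the energy $\lambda=h^{-2}$, the number of propagating Bloch waves can be of order $1/h$. All of them have to be stopped, although a perturbation which is bounded in $C^r$ has size only $O(h^r)$ at the scale of the wavelength. We achieve this by resonance, in three steps.

First, a small perturbation produces a self-intersecting closed geodesic whose Poincar\'e map is the identity to infinite order (Section~\ref{sec:geod}). For small $\eps>0$ it carries about $h^{-1+2\eps}$ localised states of the same energy. Because of the self-intersection, a conformal factor can couple these states to passing waves in any prescribed way (Section~\ref{sec:res}). Second, a small random deformation ensures that only $O(h^{-1+4\eps})$ bands contain $\lambda$ (Section~\ref{sec:random}). Third, one localised state suffices to remove one band from $\lambda$, however often the band function takes this value (Section~\ref{sec:gap}).

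Earlier constructions of periodic metrics with gaps are due to Davies and Harrell~\cite{davies-harrell}, Green~\cite{green}, Post~\cite{post}, Lled\'o and Post~\cite{lledo-post}, Khrabustovskyi~\cite{khrabustovskyi}, and Schoen and Tran~\cite{schoen-tran}. Each of them yields a finite number of gaps for a given metric. Infinitely many gaps were found by Lott~\cite{lott} on a non-periodic surface, and by Nazarov and Taskinen~\cite{nazarov-taskinen} in waveguides which degenerate at infinity. The closest result is that of Ammari, Gao and Qiu~\cite{ammari}. They prove that infinitely many gaps are $L^1$-generic in a class of doubly periodic divergence type operators with bounded measurable coefficients. Their method inserts thin layers of fixed contrast, so the perturbations are not uniformly small. In the opposite direction, finiteness is known for lower order perturbations of the Laplacian on $\R^d$~\cite{parnovski-sobolev} and for separable conformal factors on $\R^2$~\cite{vorobets}.

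Several ideas in the proof have a history. Opening gaps by resonators is familiar from graph decorations~\cite{schenker-aizenman}. Lemma~\ref{lem:jets} is a version of the jet perturbation theorems in~\cite{klingenberg-takens,carballo-miranda}. Highly degenerate periodic orbits were produced for area preserving maps in~\cite{gelfreich-turaev} and for billiards in~\cite{callis}. We use a quantum monodromy operator as in~\cite{sjostrand-zworski}. Theorem~\ref{thm:couple} is a microlocal relative of the linear independence of products of spherical harmonics on the two-sphere~\cite{cdv}. Section~\ref{sec:random} borrows the complex shift of Lloyd~\cite{lloyd} and the averaging of Wegner~\cite{wegner}.

\section{Preliminaries}

\subsection*{Floquet Theory and conformal deformations}
Let $\omega$ be a closed real one-form on $M$ whose integral over each loop is the intersection number with $\Sigma$. For $\theta\in\R$, let $\Delta_\theta$ be the operator in $L_2(M)$ with quadratic form $\int_M|\dd u+\im\theta u\omega|^2$. It is a quadratic polynomial in $\theta$, so it is also defined for complex $\theta$.

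Let $\psi$ be a primitive of $\omega$ on $\Mper$. The map $u\mapsto\e^{\im\theta\psi}u$ identifies functions on $M$ with \emph{$\theta$-periodic} functions on $\Mper$, those which the generator of $\Z$ multiplies by $\e^{\im\theta}$. It carries $\Delta_\theta$ to the Laplacian. In particular, $\Delta_{\theta+2\pi}$ is unitarily equivalent to $\Delta_\theta$. Floquet Theory~\cite{kuchment} gives $\spec\Delta_g=\bigcup_{\theta\in\R}\spec\Delta_\theta$. The quadratic form is conformally invariant in dimension two, and therefore
\begin{equation}\label{eq:floquet}
  h^{-2}\notin\spec\Delta_{(1+W)g}
  \iff h^2\Delta_\theta-1-W\text{ is invertible for all }\theta\in\R.
\end{equation}
By the Min-max Principle, the set of metrics $g$ with $\lambda\notin\spec\Delta_g$ is $C^0$-open for each $\lambda$.

\subsection*{Semiclassical tools}
The parameter $h$ runs through a sequence tending to $0$, and all statements are meant for small $h$. The letter $C$ denotes various constants independent of $h$. A family of numbers, functions or operators is \emph{moderate} if its norm is $O(h^{-C})$ for some $C$. It is \emph{negligible} if its norm is $O(h^K)$ for every $K$. A linear map is \emph{real} if it commutes with complex conjugation.

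For $0\le\eps<1/2$, the class $S_\eps$ consists of the symbols with $|\partial^\alpha a|\le C_\alpha h^{-\eps|\alpha|}$. We use the standard semiclassical calculus, for which we refer to~\cite{zworski} and~\cite[Appendix~E]{dyatlov-zworski}. In particular we need the following facts. In the first two, $P=h^2\Delta-1-W$ on a surface, with $W\in hS_0+h^2S_\eps$.

\begin{itemize}
\item[(S1)] \emph{Ellipticity and propagation.} If $u$ is moderate and $Pu=O(\delta)$, then $u=O(h^{-C}\delta+h^\infty)$ microlocally off the unit cotangent bundle. On that bundle, such a bound propagates along the geodesic flow, with a fixed loss in $C$. This remains true if $u$ depends on further variables.
\item[(S2)] \emph{WKB solutions.} Microlocally near a unit covector $(x_0,\xi_0)$ we have $1=TS+S'P$ with moderate operators $S,S'$, where
\[
  Tv(x)=\int_\R\e^{\im\varphi(x,\alpha)/h}a(x,\alpha;h)v(\alpha)\,\dd\alpha.
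\]
Here $|\dd_x\varphi|=1$, $\dd_x\varphi(x_0,0)=\xi_0$ and $\partial_\alpha\dd_x\varphi\ne0$. The amplitude $a\in S_\eps$ is supported near $(x_0,0)$ and is elliptic there.
\item[(S3)] An operator of the same form with $\alpha\in\R^2$, elliptic amplitude and $\det\partial_\alpha\partial_x\varphi\ne0$ has a moderate microlocal inverse.
\item[(S4)] \emph{Egorov's Theorem.} Let $A(s)$ be a smooth family of pseudodifferential operators on $\R$, with compactly supported classical symbols and real principal symbol $a$. The solution of $hD_sU=A(s)U$, $U(0)=1$, is a classical elliptic Fourier integral operator for the Hamiltonian flow of $-a$. It is bounded with bounded inverse, and it transports concentration along this flow.
\end{itemize}
In (S4), a moderate family $v$ is called \emph{concentrated} on a bounded set $Z(h)\subset T^*\R$ if $\Op(b)v$ is negligible for each $b\in S_\eps$ whose support has distance at least $ch^\eps$ from $Z(h)$, for some $c>0$.

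\section{Absolutely Periodic Geodesics}\label{sec:geod}

We call a prime closed geodesic \emph{absolutely periodic} if its Poincar\'e map agrees with the identity to infinite order.

\begin{theorem}\label{thm:geod}
  Let $\gamma_0$ be a simple elliptic closed geodesic of $g$, let $\Ann$ be an open annulus around it, and let $r\in\N$. There are smooth metrics conformal to $g$, and arbitrarily $C^r$-close to $g$, which have an absolutely periodic geodesic in $\Ann$ winding at least twice around $\Ann$.
\end{theorem}

The proof needs two lemmas. Along a geodesic we use Fermi coordinates $(s,y)$, so that $g=J^2\dd s^2+\dd y^2$ with $J(s,0)=1$. The nearby geodesics of $(1+W)g$, parametrised by $s$, are the trajectories of the Hamiltonian $-J\sqrt{1+W-\eta^2}$ in the $(y,\eta)$-plane. For $W=0$, the trajectory with initial point $z$ satisfies
\begin{equation}\label{eq:jacobi}
  y(s,z)=Y(s)\cdot z+O(|z|^2).
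\end{equation}
The two components of $Y$ are Jacobi fields with Wronskian $1$. Hence the direction of $Y(s)$ turns strictly monotonically.

Consider a short embedded segment $0\le s\le s_1$ and functions $W$ supported in $0<s<s_1$. Let $\kappa_W$ be the area preserving map given by the flow from $s=0$ to $s=s_1$. Let $IW(z)$ be the integral of $W$, with respect to arc length, over the unperturbed geodesic with initial point $z$.

\begin{lemma}\label{lem:jets}
  \textup{(a)} For each real homogeneous polynomial $p$ of degree $j\ge0$ there is a real $w\in C_c^\infty(0,s_1)$ with $I(w(s)y^j)=p+O(|z|^{j+1})$.

  \textup{(b)} Every area preserving $m$-jet at $0$ which has small distance $\delta$ from the $m$-jet of $\kappa_0$ is the $m$-jet of $\kappa_W$ for some $W=\sum_{j=1}^{m+1}w_j(s)y^j$. Here $W=O(\delta)$ in each $C^k$ norm, uniformly for nearby segments and metrics. If the jet fixes $0$, we can take $w_1=0$.
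\end{lemma}
\begin{proof}
  By~\eqref{eq:jacobi}, the leading term of $I(wy^j)$ is $\int w(s)(Y(s)\cdot z)^j\,\dd s$. The vector $Y(s)$ takes infinitely many directions, so the powers $(Y(s)\cdot z)^j$ span the homogeneous polynomials of degree $j$. This proves (a).

  The derivative of $W\mapsto\kappa_0^{-1}\kappa_W$ at $W=0$ is the Hamiltonian vector field of $-\frac12IW$. By (a), the map from a suitable finite-dimensional space of functions $W$ to the manifold of area preserving $m$-jets is a submersion at $0$. Now (b) follows from the Implicit Function Theorem.
\end{proof}

\begin{lemma}\label{lem:bif}
  Let $m\ge1$ and $n=m+r+1$. Suppose that in some symplectic coordinate $z\in\C$ the Poincar\'e map of a prime closed geodesic $\gamma$ is
  \[
    z\mapsto\e^{\im\varphi(|z|^2)}z+O(|z|^{n+1}),
  \]
  where $\e^{\im\varphi(0)}$ has finite order $q\ge2$. For small $\varrho>0$ there is a smooth conformal perturbation, of size $O(\varrho^2)$ in $C^r$, with a prime closed geodesic close to the $q$-fold iterate of $\gamma$, whose Poincar\'e map has the same $m$-jet as
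  \begin{equation}\label{eq:model}
    z\mapsto\e^{\im q(\varphi(|z|^2)-\varphi(\varrho^2))}z
    \qquad\text{at }z=\varrho.
  \end{equation}
\end{lemma}
\begin{proof}
  By Lemma~\ref{lem:jets}(b), a perturbation which is $O(\varrho^2)$ in each $C^k$ norm replaces $\varphi$ by $\varphi-\varphi(\varrho^2)+\varphi(0)$. The $m$-jet at $z=\varrho$ of the $q$-th iterate of the new Poincar\'e map then differs from~\eqref{eq:model} by $O(\varrho^{n+1-m})=O(\varrho^{r+2})$.

  The geodesic starting at $z=\varrho$ makes $q$ loops. Up to $O(\varrho^2)$, their $y$-coordinates are $\varrho$ times $q$ distinct Jacobi fields. On a suitable fixed $s$-interval the loops are therefore at least $c\varrho$ apart, with $c>0$. We apply Lemma~\ref{lem:jets}(b) to a segment of the first loop over this interval. It gives a function $W=O(\varrho^{r+2})$ which corrects the jet. We cut $W$ off at distance $c\varrho/2$ from the segment, after which its $C^r$ norm is $O(\varrho^2)$. The loops move only by $O(\varrho^{r+2})$. So the cut-off equals $1$ near the first loop and vanishes near the others, and the jet is as required. The resulting closed geodesic is prime because its loops are distinct.
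\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geod}]
  Put $m=r+1$. By Lemma~\ref{lem:jets}(b), we may assume that the linearised Poincar\'e map of $\gamma_0$ has finite order $q>3m+1$. Then there is a Birkhoff normal form as in Lemma~\ref{lem:bif} with $n=3m$. After another small perturbation, $\varphi'(0)\ne0$. Lemma~\ref{lem:bif} gives a closed geodesic whose Poincar\'e map has the $2m$-jet~\eqref{eq:model}.

  In symplectic polar coordinates $(x,p)$, the map~\eqref{eq:model} is $(x,p)\mapsto(x+H'(p),p)$, where $H$ has a non-degenerate critical point with value $0$ at $p=\varrho^2/2$. Write $H=\pm\tilde p(p)^2/2$ and put $\tilde x=x/\tilde p'(p)$. These coordinates are symplectic, and in them the map is the \emph{linear} shear $(\tilde x,\tilde p)\mapsto(\tilde x\pm\tilde p,\tilde p)$. A shear is a limit of elliptic matrices of finite order, and each of these is conjugate to a rotation. By Lemma~\ref{lem:jets}(b), we can therefore arrange the hypothesis of Lemma~\ref{lem:bif} with $n=2m$ and constant $\varphi$. We obtain a prime closed geodesic $\gamma$, close to an iterate of $\gamma_0$ of order at least two, whose Poincar\'e map is $z+O(|z|^{m+1})$.

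  It remains to remove the higher terms. Suppose that the Poincar\'e map is $z+O(|z|^j)$ with $j>m$. Its term of degree $j$ is the Hamiltonian vector field of a homogeneous polynomial of degree $j+1$. A perturbation $w(s)y^{j+1}\chi(y/\varrho_j)$, with a cut-off $\chi$ equal to $1$ near $0$, changes the $j$-jet linearly in $w$. By Lemma~\ref{lem:jets}(a), we can choose $w$ so as to cancel this term. The $C^j$ norm of the perturbation is $O(\varrho_j)$. If $\varrho_j\to0$ fast enough, the sum over $j$ converges in $C^\infty$ and is as small in $C^r$ as we wish.
\end{proof}

The next lemma will give Theorem~\ref{thm:flat}.

\begin{lemma}\label{lem:flat}
  Every smooth metric $g$ on the torus which is sufficiently $C^2$-close to a flat metric $g_0$ is a $C^\infty$-limit of metrics in $\Ell$ conformal to $g$.
\end{lemma}
\begin{proof}
  Take $\Sigma$ straight, and choose a straight closed transversal meeting it once. The geodesics nearly parallel to $\Sigma$ define an exact symplectic return map $\kappa$ on an annulus with coordinates $(y,\eta)$. It is $C^1$-close to the map $(y+f(\eta),\eta)$ belonging to $g_0$, where $f(0)=0$ and $f'\ne0$. Hence there are periodic functions $\eta(y)$ and $G(y)$ with $\kappa(y,\eta(y))=(y,\eta(y)+G(y))$. Exactness gives $\oint G\,\dd y=0$. So $G$ has a zero with $G'\ge0$ and a zero with $G'\le0$.

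  Each zero of $G$ gives a simple closed geodesic homologous to $\Sigma$. Differentiating and using $\det D\kappa=1$, we find $\tr D\kappa-2=bG'$ at such a zero, where $b$ is close to $f'(0)$. Thus one of these geodesics has trace at most $2$ and close to $2$. If the trace equals $2$, Lemma~\ref{lem:jets}(b) makes it elliptic.
\end{proof}

\section{Resonant States}\label{sec:res}

From now on, $g$ is a metric given by Theorem~\ref{thm:geod}, and $\gamma\subset\Ann$ is its absolutely periodic geodesic, of length $L$. We take $\Ann$ thin, so that there is a parallel annulus $\mathcal R$ disjoint from $\overline\Ann$. The form $\omega$ will be supported in $\mathcal R$. We fix $r\in\N$ and put
\[
  h\in\Bigl\{\frac L{2\pi n};\ n\in\N\Bigr\},\qquad
  \eps=\frac1{200r},\qquad \rho=h^\eps.
\]
Let $\Lambda=\Lambda^+\cup\Lambda^-$ be the union of the two orbits of the geodesic flow over $\gamma$.

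Since $\gamma$ winds at least twice around $\Ann$, it intersects itself. Since it is prime, all its self-intersections are transversal. Hence every geodesic through a point of $\gamma$ crosses a branch of $\gamma$ transversally: either it does so at once, or it is $\gamma$ itself. By compactness, $\gamma$ has an open neighbourhood $\Omega\Subset\Ann$ with the following property:
\begin{equation}\label{eq:cross}
  \parbox{0.8\textwidth}{every unit covector over $\overline\Omega$ is joined by a geodesic segment in $\Ann$ to a transversal crossing with a branch of $\gamma$.}
\end{equation}

\begin{theorem}\label{thm:res}
  There are a real function $W_0\in hS_0$ supported in $\Omega$, a function $\beta\in S_\eps$ on $M$ with $0\le\beta\le1$, and conjugation invariant subspaces $E\subset E'\subset C_c^\infty(\Omega)$, with the following properties. Put $P_0=h^2\Delta-1-W_0$, and let $\Pi,\Pi'$ be the orthogonal projections onto $E,E'$.
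  \begin{enumerate}
  \item[(i)] $\dim E=\rho^2/h+O(1)$ and $\dim E'=1.44\,\rho^2/h+O(1)$.
  \item[(ii)] $P_0\Pi'$ and $\beta\Pi$ are negligible. Bounded families in $E'$ are microlocally negligible off $\Lambda$.
  \item[(iii)] If $u$ is bounded in $L_2(M)$, $\beta u$ is negligible, and $P_0u$ is negligible on $\Ann$, then $u-\Pi'u$ is negligible. This holds along any subsequence of $h$.
  \end{enumerate}
\end{theorem}

Fermi coordinates define an immersion $\pi$ of a thin tube $(\R/L\Z)\times(-y_0,y_0)$ into $\Omega$. Suppose that $W_0\sim\sum_{j\ge0}h^{j+1}w_j$, with real $w_j$ supported near a short segment of $\gamma$ free of self-intersections. On the tube we have
\[
  JP_0=hD_s\,J^{-1}hD_s-B,\qquad B=J(1+W_0)-hD_y\,J\,hD_y .
\]
Near $(y,\eta)=0$ we solve the equation $[hD_s,J^{-1}A]+J^{-1}A^2=B$ order by order in $h$. This gives an $L$-periodic family $A(s)$ as in (S4), with principal symbol $J\sqrt{1-\eta^2}$ near $0$, such that microlocally there
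\begin{equation}\label{eq:factor}
  JP_0=(hD_s+J^{-1}AJ)\,J^{-1}(hD_s-A).
\end{equation}
Let $U(s)$ be the corresponding evolution.

\begin{lemma}\label{lem:mono}
  The functions $w_j$ can be chosen so that $U(L)v-v$ is negligible whenever $v$ is concentrated on the disc $|z|\le2\rho$.
\end{lemma}
\begin{proof}
  Call a function of $z$ \emph{flat} if it vanishes to infinite order at $0$. Write $\equiv$ for equality of classical symbols, or operators, up to flat terms at each order in $h$. The Poincar\'e map has a generating function $y\eta+\varphi_1$ with $\varphi_1$ flat. Interpolating with $y\eta+t\varphi_1$, we see that near $0$ it is the time-one map of a flat time-dependent Hamiltonian. Let $U_0$ be the unitary quantisation of this flow. Then $U_0v-v$ is negligible for $v$ as in the statement, and $U_0QU_0^*\equiv Q$ for every classical operator $Q$.

  The action along $\gamma$ is $L$, and $\e^{\im L/h}=1$. So microlocally near $0$ we have $U(L)=\Op(m)U_0$ with an elliptic symbol $m\sim\sum h^jm_j$. It suffices to achieve $m\equiv1$.

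  For two solutions of $P_0u=0$, the flux $\iprod{J^{-1}hD_su}{u'}+\iprod u{J^{-1}hD_su'}$, taken in $L_2(\dd y)$, does not depend on $s$. Consequently $U(L)^*QU(L)=Q$ microlocally near $0$, where $Q=J^{-1}A+A^*J^{-1}$ at $s=0$ is elliptic. Therefore
  \begin{equation}\label{eq:unitary}
    \Op(m)^*Q\Op(m)\equiv Q .
  \end{equation}
  Adding $h^{j+1}w$ to $W_0$ adds $\frac12h^{j+1}wJ(1-\eta^2)^{-1/2}+O(h^{j+2})$ to the symbol of $A$. Up to flat terms, this multiplies $m$ by $\exp(\frac\im2h^jIw)+O(h^{j+1})$. By Lemma~\ref{lem:jets}(a) and Borel's Lemma, $Iw$ can have any real Taylor series at $0$.

  Equation~\eqref{eq:unitary} gives $|m_0|^2\equiv1$, so we can choose $w_0$ with $m_0\equiv1$. If $m\equiv1+h^jm_j+O(h^{j+1})$ with $j\ge1$, then~\eqref{eq:unitary} gives $m_j+\overline{m_j}\equiv0$, so we can choose $w_j$ with $m_j\equiv0$. A Borel sum in $h$ defines $W_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
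  Let $\mathcal H_a$ be the spectral subspace of $y^2+h^2D_y^2$ for the interval $[0,a^2\rho^2]$. Its dimension is $a^2\rho^2/(2h)+O(1)$. After rescaling by $\rho$, the functional calculus shows that bounded families in $\mathcal H_a$ are concentrated on $|z|\le a\rho$. Conversely, a family concentrated on $|z|\le a'\rho$ with $a'<a$ has negligible distance from $\mathcal H_a$.

  For $v\in\mathcal H_2$, the function $U(s)v$ is $L$-periodic up to a negligible error, by Lemma~\ref{lem:mono}. We make it periodic with a partition of unity in $s$, cut it off to $|y|<y_0$, and push it forward by $\pi$, summing over preimages. Call the result $\mathcal Tv$. By~\eqref{eq:factor}, $P_0\mathcal T$ is negligible. Different branches and different directions of $\gamma$ are disjoint in phase space, so $\norm{\mathcal Tv+\overline{\mathcal Tv'}}$ is comparable to $\norm v+\norm{v'}$. We put
  \[
    E=\mathcal T\mathcal H_1+\overline{\mathcal T\mathcal H_1},\qquad
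    E'=\mathcal T\mathcal H_{1.2}+\overline{\mathcal T\mathcal H_{1.2}} .
  \]
  The vector $Y(s)$ in~\eqref{eq:jacobi} is $L$-periodic, since the linearised Poincar\'e map is the identity. Let $0\le\beta_0\le1$ be smooth, with $\beta_0=0$ on $[-1.05,1.05]$ and $\beta_0=1$ outside $[-1.1,1.1]$. Define
  \[
    \beta(x)=\prod_{(s,y)\in\pi^{-1}(x)}\beta_0\Bigl(\frac y{\rho|Y(s)|}\Bigr).
  \]
  Now (i) is clear, and (ii) follows from (S4) and~\eqref{eq:jacobi}.

  Let $u$ be as in (iii). It is negligible away from $\gamma$. By (S1), its wave front set is a union of orbits which stay over $\gamma$, so it lies in $\Lambda$. We pull $u$ back to the tube and cut it off microlocally near the two orbits over $y=0$. Up to a negligible error this gives $u=\pi_*u_++\pi_*u_-$, where $P_0u_\pm$ and $(\beta\circ\pi)u_\pm$ are negligible. The first factor in~\eqref{eq:factor} is elliptic on $\Lambda^+$. Hence, up to a negligible error, $u_+(s,\cdot)=U(s)v$, where $v$ has wave front set in $\{0\}$.

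  The vector $Y$ is periodic and turns monotonically, so it takes every direction. We can therefore choose finitely many points $s_i$, none of them a self-intersection, such that for small $z$
  \[
    \max_i|y(s_i,z)|/|Y(s_i)|\ge0.98\,|z| .
  \]
  The function $U(s_i)v$ is negligible on $|y|\ge1.1\rho|Y(s_i)|$. By (S4), $v$ is concentrated on $|z|\le1.15\rho$, so it has negligible distance from $\mathcal H_{1.2}$. The same argument applies to $\overline{u_-}$, and (iii) follows.
\end{proof}

\subsection*{Coupling by a conformal factor}
We now show that multiplication by a function can act on $E$ in an arbitrary way, modulo the range of the operator. This is the step which needs dimension two.

\begin{theorem}\label{thm:couple}
  Let $0\le t\le h^2$ and $P_1=P_0-t\beta$. There is a constant $C$ such that the following holds for each $K$ and all $h\le h(K)$. If $F\colon E\to L_2(\Omega)$ is real and $\Pi F$ is symmetric, then there are a real function $V\in C^r(M)$ and a real map $w\colon E\to H_0^2(\Ann)$ with
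  \[
    \norm V_{C^r}+\norm w\le h^{-C}\norm F,\qquad
    \norm{V|_E-F-P_1w}\le h^K\norm F .
  \]
\end{theorem}
It is important that $C$ does not depend on $K$.
\begin{proof}
  Let $\phi_1,\dots,\phi_n$ be a real orthonormal basis of $E$, and put $F_a=F\phi_a$. Consider the map of real Hilbert spaces
  \[
    \mathcal L\colon H_0^{r+2}(\Ann)\oplus H_0^2(\Ann)^n\to L_2(\Ann)^n,\qquad
    \mathcal L(V,w)=(V\phi_a-P_1w_a)_a .
  \]
  Its adjoint sends $G=(G_a)$ to $\sum_aG_a\phi_a\in H^{-r-2}$ and $(-P_1G_a)_a\in(H^{-2})^n$. By the Hahn--Banach Theorem and the Sobolev embedding, it suffices to prove, for every $K$, that
  \begin{equation}\label{eq:dual}
    \Bigl|\sum_a\iprod{F_a}{G_a}\Bigr|\le h^{-C}\norm F\,\delta,
    \qquad\delta:=\norm{\mathcal L^*G}+h^K\norm G .
  \end{equation}
  Call a quantity \emph{small} if it is $O(h^{-C}\delta)$ with $C$ independent of $K$ and $G$. We work on a compact part of $\Ann$ whose interior contains $\overline\Omega$ and the segments in~\eqref{eq:cross}. There, by ellipticity, cutting off $G_a$ to a bounded region of phase space changes it by a small amount. After doing so, smallness in one Sobolev norm implies smallness in any other fixed one.

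  Consider the symmetric kernel
  \[
    k(x,x')=\sum_a\bigl(G_a(x)\phi_a(x')+\phi_a(x)G_a(x')\bigr).
  \]
  Applying $P_1$ in either variable gives a small function, because $P_1\Pi$ is negligible. The restriction $k(x,x)$ is small as well. We claim that $k$ is small on $\Omega\times\Omega$. By (S1) and Theorem~\ref{thm:res}(ii), we only need to consider pairs of unit covectors of which one, say the second, lies in $\Lambda$. By~\eqref{eq:cross}, we can move the two covectors separately along the geodesic flow until they have the same base point and are linearly independent. By (S1), it is enough to prove smallness at such a point $(x_0,\xi_1;x_0,\xi_2)$.

  Apply (S2) in both variables. Microlocally at this point, $k=(T_1\otimes T_2)k_0$ up to a small error, for some $k_0$ of norm $O(h^{-C}\norm G)$. In two dimensions, the only pairs of unit covectors with sum $\xi_1+\xi_2$ are $(\xi_1,\xi_2)$ and $(\xi_2,\xi_1)$. They contribute equally to $k(x,x)$, since $k$ is symmetric. So microlocally at $(x_0,\xi_1+\xi_2)$, and up to a small error,
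  \[
    k(x,x)=2\int_{\R^2}\e^{\im(\varphi_1(x,\alpha_1)+\varphi_2(x,\alpha_2))/h}
    a_1a_2\,k_0(\alpha)\,\dd\alpha .
  \]
  Differentiating $|\dd_x\varphi_i|=1$ shows that the non-zero covector $\partial_{\alpha_i}\dd_x\varphi_i$ is orthogonal to $\xi_i$ at $(x_0,0)$. These two covectors are therefore independent, and (S3) applies. Hence $k_0$ is microlocally small at the point $(0,-\partial_\alpha(\varphi_1+\varphi_2)(x_0,0))$. This is the only point which contributes to $(T_1\otimes T_2)k_0$ at $(x_0,\xi_1;x_0,\xi_2)$. The claim follows by compactness.

  Integrating $k$ against $\phi_b(x')$ shows that $Z_b=G_b+\sum_a\iprod{G_a}{\phi_b}\phi_a$ is small on $\Omega$. Since $\Pi F$ is symmetric,
  \[
    \sum_b\iprod{F_b}{G_b}=\sum_b\iprod{F_b-\tfrac12\Pi F_b}{Z_b},
  \]
  and~\eqref{eq:dual} follows.
\end{proof}

\section{Random Conformal Deformation}\label{sec:random}

We have no information on the geodesic flow away from $\gamma$. In this section a small random deformation supplies the control of the Bloch waves that we need.

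Let $(x_1,x_2)\in(-1,1)\times\R/\Z$ be coordinates on $\mathcal R$, and let $\ell=1/\lceil\rho^{-20}\rceil$. We take $\omega=\dd(\psi_0(x_1/\ell))$, where $\psi_0$ is a smooth step function, so that $\omega$ is supported in $|x_1|\le\ell$. Choose smooth functions $\chi_j\ge0$, $1\le j\le1/\ell$, supported in discs of radius $O(\ell)$ with bounded overlap, such that $|\partial^\alpha\chi_j|\le C_\alpha\ell^{-|\alpha|}$. We require that $\chi=\sum\chi_j\le1$, with equality on $|x_1|\le2\ell$. For $t\in[0,h^2]$ and $\zeta\in\R^{1/\ell}$ put
\begin{equation}\label{eq:P}
  P(\theta)=h^2\Delta_\theta-1-W_1+\Pi',\qquad
  W_1=W_0+t\beta+h^{1/2}\sum_j\zeta_j\chi_j .
\end{equation}
The auxiliary term $\Pi'$ moves the resonant states away from $0$. It will be removed in Section~\ref{sec:gap}.

We call $\zeta$ \emph{admissible} if $|\zeta_j|\le h^{-1/8}$ for all $j$. In this case $\norm{W_1}_{C^r}=O(h^{1/4})$. For real $\theta$ we then have $P(\theta)\ge-2$, and at most $n_0=Ch^{-2}$ eigenvalues of $P(\theta)$ are less than $1$. With $\dot P=\partial_\theta P$, we also have
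\begin{equation}\label{eq:taylor}
  \begin{gathered}
    P(\theta+z)=P(\theta)+z\dot P(\theta)+z^2h^2|\omega|^2,\\
    h^2|\omega|^2\le1,\qquad\norm{\dot P(\theta)u}\le\norm{P(\theta)u}+\norm u .
  \end{gathered}
\end{equation}
Let $N(\theta)$ be the number of negative eigenvalues of $P(\theta)$.

\begin{theorem}\label{thm:random}
  There are $t\in[0,h^2]$, an admissible $\zeta$, and a fixed power $\tau$ of $h$ such that:
  \begin{enumerate}
  \item[(i)] $\norm{P(\theta)^{-1}}\le h^{-C}/|\Im\theta|$ for $0<|\Im\theta|\le\tau$;
  \item[(ii)] for each real interval of length $\tau$ there is a sign such that $\pm\iprod{\dot P(\theta)u}u\ge\tau\norm u^2$ for all $\theta$ in the interval and all $u\in\ker P(\theta)$;
  \item[(iii)] $\max N-\min N\le2\rho^4/h$.
  \end{enumerate}
\end{theorem}

We prepare the proof with three lemmas.

\begin{lemma}\label{lem:sard}
  There are fixed powers $b$ and $\sigma$ of $h$ such that the following holds for all admissible $\zeta$.
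  \begin{enumerate}
  \item[(a)] For $\theta\in\R$ and $\delta\le b$, the set of $t$ with $\dist(0,\spec P(\theta))\le\delta$ has measure at most $2n_0\delta/b$.
  \item[(b)] For all $t$ outside a set of measure $O(h^3)$ we have $|\iprod{\dot P(\theta)u}u|>\sigma$ for all $\theta\in\R$ and all unit vectors $u$ in the spectral subspace of $P(\theta)$ for $[-\sigma^2,\sigma^2]$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  We first show that there is a power $b$ of $h$ such that, for all real $\theta$, all $t$ and all admissible $\zeta$,
  \begin{equation}\label{eq:obs}
    \norm u=1,\quad\norm{P(\theta)u}\le b\quad\Longrightarrow\quad\iprod{\beta u}u\ge b .
  \end{equation}
  Otherwise there are, along a subsequence, unit vectors $u$ for which $P(\theta)u$ and $\beta u$ are negligible. Then $(P_0+\Pi')u$ is negligible on $\Ann$. Taking the inner product with $\Pi'u$ shows that $\Pi'u$ is negligible. Now Theorem~\ref{thm:res}(iii) shows that $u$ is negligible, which is absurd.

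  Each eigenvalue is non-increasing in $t$. By~\eqref{eq:obs}, its derivative is at most $-b$ while it lies in $[-b,b]$. This gives (a).

  For (b), put $\sigma=b^2h^9$. Let $\Phi(\theta,t)$ be the sum of the negative eigenvalues of $P(\theta)$, minus $(n_0+1)\theta^2$. Suppose that the conclusion of (b) fails at $t$, for some $\theta\in[-\pi,\pi]$ and some $u$. Let $Q$ be the spectral projection for $(-\infty,-\sigma^2)$, and put
  \[
    p=\tr Q\dot P(\theta)-2(n_0+1)\theta,\qquad q=\tr Q\beta .
  \]
  Both numbers are $O(n_0)$. The sum of the negative eigenvalues is the minimum of $\tr Q'P$ over finite rank projections $Q'$. At $(\theta,t)$, both $Q$ and $Q+\iprod\cdot uu$ attain this minimum up to $2n_0\sigma^2$. We use them as trial projections at $(\theta+\theta',t+t')$. By~\eqref{eq:taylor}, the first gives
  \begin{equation}\label{eq:concave}
    \Phi(\theta+\theta',t+t')\le\Phi(\theta,t)+2n_0\sigma^2+p\theta'-qt'-\theta'^2 .
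  \end{equation}
  By~\eqref{eq:obs}, the second gives for $t'\ge0$ the same inequality with $\sigma|\theta'|-bt'$ added on the right.

  Take two exceptional values $t_1<t_2$ whose data satisfy $|p_1-p_2|\le\sigma$ and $|q_1-q_2|\le b/2$. Use the second inequality from $(\theta_1,t_1)$ to $(\theta_2,t_2)$, use~\eqref{eq:concave} in the opposite direction, and add. We obtain
  \[
    \tfrac b2(t_2-t_1)\le4n_0\sigma^2+2\sigma|\theta_2-\theta_1|-2(\theta_2-\theta_1)^2\le5n_0\sigma^2 .
  \]
  So the exceptional set is covered by $O(n_0^2/(\sigma b))$ intervals of length $10n_0\sigma^2/b$. Its measure is $O(n_0^3\sigma/b^2)=O(h^3)$.
\end{proof}

Now let the $\zeta_j$ be independent standard Gaussian variables, and write $\Ex_\zeta$ for the expectation over them. The probability that $\zeta$ is not admissible is $O(\exp(-h^{-1/4}/3))$.

\begin{lemma}\label{lem:mean}
  Let $f\in C_c^\infty(-4,1)$ have integral $0$ and be moderate in each $C^k$ norm. Then $\Ex_\zeta[\tr f(P(\theta))-\tr f(P(0))]$ is negligible, uniformly in $t$ and $\theta\in\R$.
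\end{lemma}
\begin{proof}
  We use the Helffer--Sj\"ostrand formula~\cite{zworski} for a primitive of $f$, differentiated once. It reduces the claim to the following: for $|z|\le10$ and $\Im z>0$, the function $\Ex_\zeta\tr(P(\theta)-z)^{-2}$ of $\theta\in\R$ is constant up to a negligible multiple of $(\Im z)^{-2}$.

  The resolvent is holomorphic and bounded in the region $\Im\zeta_j\ge0$. Shifting each $\zeta_j$ to $\zeta_j+\im$ gives
  \begin{equation}\label{eq:shift}
    \Ex_\zeta\tr(P(\theta)-z)^{-2}
    =\e^{1/(2\ell)}\,\Ex_\zeta\bigl[\e^{-\im\sum\zeta_j}\tr(P(\theta)-\im h^{1/2}\chi-z)^{-2}\bigr].
  \end{equation}
  The last trace is $O(h^{-C}(1+|\zeta|)^2(\Im z)^{-2})$, and $1/\ell=O(h^{-1/10})$. So the non-admissible $\zeta$ can be ignored.

  Let $\zeta$ be admissible, let $\theta\in\R$ and $|\vartheta|\le h^{-1/4}$, and put $v=(P(\theta+\im\vartheta)-\im h^{1/2}\chi-z)u$. Write $Du=h(\dd u+\im\theta u\omega)$. The imaginary part of $\iprod vu$ gives
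  \[
    h^{1/2}\int\chi|u|^2+\Im z\,\norm u^2\le2\int|h\vartheta\omega|\,|u|\,|Du|+\norm v\norm u .
  \]
  Let $\chi_0$ be a cut-off equal to $1$ on $\supp\omega$ and supported where $\chi=1$, with $|h\,\dd\chi_0|\le1$. The real part of $\iprod v{\chi_0^2u}$ gives
  \[
    \norm{\chi_0Du}^2\le C\int\chi|u|^2+C\norm v\norm u .
  \]
  Since $|h\vartheta\omega|=o(h^{1/2})$, the two estimates imply $\norm u\le2\norm v/\Im z$. The operator has index $0$, so it is invertible. By elliptic regularity, its inverse has Hilbert--Schmidt norm $O(h^{-C}/\Im z)$.

  Thus the trace on the right of~\eqref{eq:shift} is $2\pi$-periodic, holomorphic and $O(h^{-C}(\Im z)^{-2})$ in the strip $|\Im\theta|\le h^{-1/4}$. Its Fourier series shows that its oscillation on $\R$ is smaller by a factor $O(\exp(-h^{-1/4}))$. This outweighs $\e^{1/(2\ell)}$.
\end{proof}

\begin{lemma}\label{lem:infl}
  Let $\theta\in\R$, and let $\zeta,\zeta'$ be admissible vectors which differ in one coordinate. Suppose that $P(\theta)$ and $P(0)$ have moderate inverses for both $\zeta$ and $\zeta'$. Then the two values of $N(\theta)-N(0)$ differ by at most $5\ell^{3/4}/h$.
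\end{lemma}
\begin{proof}
  We may assume that passing from $\zeta$ to $\zeta'$ replaces $P(\theta)$ by $P(\theta)-w$, where $w\ge0$ is supported in a disc $B\subset\mathcal R$ of radius $C\ell$. By the Birman--Schwinger principle, $N(\theta)$ increases by the number of eigenvalues greater than $1$ of
  \[
    G_\theta=w^{1/2}\e^{\im\theta\psi}P(\theta)^{-1}\e^{-\im\theta\psi}w^{1/2},
  \]
  where $\psi$ is a primitive of $\omega$ on $\mathcal R$. The operators $(1-G_\theta)^{-1}$ and $(1-G_0)^{-1}$ are moderate by assumption. It is therefore enough to show that $G_\theta-G_0$ has rank at most $5\ell^{3/4}/h$, up to a negligible error.

  For a unit vector $v\in L_2(B)$, the function $u=\e^{\im\theta\psi}P(\theta)^{-1}\e^{-\im\theta\psi}v-P(0)^{-1}v$ is moderate and solves $P(0)u=0$ on the doubled disc. By interior elliptic estimates, each derivative of $u$ costs a factor $O(1/h)$. So each angular derivative on $\partial B$ costs $O(\ell/h)$. It follows that the Cauchy data of $u$ on $\partial B$ change negligibly if we delete their Fourier modes of order greater than $\ell^{3/4}/h$. At most $5\ell^{3/4}/h$ coefficients remain. By Green's formula, $P(0)(1_Bu)$ is a moderate linear function of the Cauchy data with values in $H^{-2}(M)$. Since $P(0)^{-1}\colon H^{-2}\to L_2$ is moderate, the claim follows.
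\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
  Let $t$ be uniformly distributed on $[0,h^2]$ and independent of $\zeta$. With probability $1-O(h)$, the vector $\zeta$ is admissible and the conclusion of Lemma~\ref{lem:sard}(b) holds. In that case the form of $\dot P(\theta)$ has a fixed sign on the spectral subspace in question, because the unit sphere of this subspace is connected.

  Put $\tau=\sigma^4$. Let $\theta\in\R$, $|z|\le\tau$, $\norm u=1$ and $\norm{P(\theta+z)u}\le\tau$. By~\eqref{eq:taylor}, $\norm{P(\theta)u}\le3\tau$. So $u$ has distance at most $3\sigma^2$ from that subspace, and $\pm\iprod{\dot P(\theta)u}u\ge\sigma/2$, with a sign depending only on $\theta$. For real $z$ this gives (ii). For $z=\im\vartheta$ we have $\Im\iprod{P(\theta+z)u}u=\vartheta\iprod{\dot P(\theta)u}u$, which gives (i).

  By (ii), $N$ is monotone on each interval of length $\tau$. So it suffices to bound $Z=N(\theta)-N(0)$ at $O(1/\tau)$ fixed points $\theta$. We show that $|Z|>\rho^4/h$ has negligible probability, uniformly in $\theta$. A union bound then proves (iii).

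  Fix $p\ge2$, and let $\norm\cdot_p$ be the $L_p$ norm in $(t,\zeta)$. The number of eigenvalues below $1$ has all its $L_p$ norms of order $h^{-2}$. By Lemma~\ref{lem:sard}(a), we can choose $K$ so large that, outside an event of probability $h^{5p}$, the vector $\zeta$ is admissible and neither $P(\theta)$ nor $P(0)$ has spectrum in $[-h^K,h^K]$. By H\"older's Inequality, such events contribute $o(1)$ to the norms below.

  Choose a uniformly bounded $f$ as in Lemma~\ref{lem:mean}, with $f=1$ on $[-2,-h^K]$ and $f=0$ on $[h^K,\infty)$. That lemma gives $\norm{\Ex_\zeta Z}_p=o(1)$. Next, let $Z^{(j)}$ be obtained from $Z$ by replacing $\zeta_j$ by an independent copy. Lemma~\ref{lem:infl} gives $\norm{Z-Z^{(j)}}_p\le6\ell^{3/4}/h$. The difference $Z-\Ex_\zeta Z$ is the sum of the martingale differences $\Ex[Z-Z^{(j)}\mid t,\zeta_1,\dots,\zeta_j]$. Burkholder's Inequality~\cite{burkholder} states, in particular, that $\norm{\sum d_j}_p\le C_p(\sum\norm{d_j}_p^2)^{1/2}$ for martingale differences $d_j$. Hence
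  \[
    \norm Z_p\le C_p\,\ell^{-1/2}\ell^{3/4}/h\le C_p\,\rho^5/h .
  \]
  So $|Z|>\rho^4/h$ has probability $O(\rho^p)$, and $p$ is arbitrary.
\end{proof}

\section{Opening a Gap}\label{sec:gap}

We fix $t$ and $\zeta$ as in Theorem~\ref{thm:random}. The results of the introduction will follow from the next theorem.

\begin{theorem}\label{thm:gap}
  There are real functions $W\in C^\infty(M)$, with $\norm W_{C^r}\to0$ as $h\to0$, such that $h^2\Delta_\theta-1-W$ is invertible for all $\theta\in\R$.
\end{theorem}

We first make $P(\theta)$ invertible by attaching one abstract resonator for each band. This needs an elementary lemma.

\begin{lemma}\label{lem:rational}
  Let $x_1<\dots<x_k$ be points of $[-1,1]$ with mutual distances at least $d$, where $d$ is small. There is a real rational function $R$ with $|R(\infty)|\le1$, whose poles are simple and are exactly the $x_j$, such that $|R|\ge1/3$ within distance $d^3$ of $[-1,1]$ in $\C$. Its residues alternate in sign and have modulus at most $4d^{-3}$.
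\end{lemma}
\begin{proof}
  Let $R$ be the product of the functions
  \[
    q_{a,b}(x)=\frac12\Bigl(\frac{x-a}{x-b}+\frac{x-b}{x-a}\Bigr),\qquad
    (a,b)=(x_1,x_2),\ (x_3,x_4),\ \dots,
  \]
  with an extra factor $1/(x-x_k)$ if $k$ is odd. In the variable $w=(2x-a-b)/(b-a)$ we have $1/q_{a,b}=(w^2-1)/(w^2+1)$. So $|1/q_{a,b}|\le1+Cd^2$ for $|\Im x|\le d^3$. There are $O(1/d)$ factors, and the lower bound follows. Since $R$ has no zero between consecutive poles, the residues alternate.

  For real $x\notin[a,b]$, the value $q_{a,b}(x)$ is at most the distance from $x$ to the far endpoint divided by the distance to the near one. The intervals $[a,b]$ are disjoint. So the product of these ratios, over all intervals lying strictly on one side of $x_j$, telescopes to at most $2/d$. The residues of $q_{a,b}$ have modulus at most $1$, and the bound on the residues of $R$ follows.
\end{proof}

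\begin{lemma}\label{lem:border}
  There are $m\le2\rho^4/h$, a moderate real map $F\colon\C^m\to L_2(\Omega)$ and a moderate real symmetric matrix $X$ such that
  \[
    \mathcal B(\theta)=\begin{pmatrix}P(\theta)&F\\F^*&X\end{pmatrix}
  \]
  has a moderate inverse in $L_2(M)\oplus\C^m$, uniformly in $\theta\in\R$.
\end{lemma}
\begin{proof}
  \emph{A source for each Bloch wave.} The curve $\gamma$ separates the two boundary circles of $\Ann$. So there is a fixed smooth real function $\Theta$ on $\Ann$, with $\supp\dd\Theta\subset\Omega$, which passes from $0$ at one boundary circle to $1$ at the other, in the direction of the generator of $\Z$. For $\theta_0\in\R$ and $u\in\ker P(\theta_0)$, put $f_u=\im[P(0),\Theta]u$ on $\Ann$. This function is supported in $\Omega$, and we extend it by zero.

  We solve $P(\theta)v=f_u$ explicitly. Let $q=\e^{\im(\theta-\theta_0)}\ne1$. Regard $u$ as a $\theta_0$-periodic solution on $\Mper$. Multiply it by the function which equals $\im q^n(\Theta+(q-1)^{-1})$ on the $n$-th copy of $\Ann$ and is constant between consecutive copies. The constants match, and the product is $\theta$-periodic. It gives a solution $v=v_u(\theta)$ with
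  \begin{equation}\label{eq:solution}
    v_u(\theta)=\im\bigl(\Theta-\tfrac12\bigr)u+\tfrac12\cot\Bigl(\frac{\theta-\theta_0}2\Bigr)u
    \qquad\text{on }\Ann .
  \end{equation}
  In particular, $f_u\perp\ker P(\theta)$ for real $\theta\notin\theta_0+2\pi\Z$. Moreover, $v_u(\theta)=u/(\theta-\theta_0)+O(1)$ on $M$ as $\theta\to\theta_0$. Hence $\iprod{f_u}{u'}=\iprod{\dot P(\theta_0)u}{u'}$ for $u'\in\ker P(\theta_0)$.

  \emph{A source for each band.} Let $\lambda_1(\theta)\le\lambda_2(\theta)\le\dots$ be the eigenvalues of $P(\theta)$. They are $2\pi$-periodic, and they are even because $\overline{P(\theta)u}=P(-\theta)\overline u$. By Theorem~\ref{thm:random}(ii), each $\lambda_n$ changes sign at each of its zeros, and these zeros are more than $\tau$ apart. In particular, $0$ and $\pi$ are not zeros. By Theorem~\ref{thm:random}(iii), the number $m$ of indices $n$ for which $\lambda_n$ has a zero is at most $2\rho^4/h$. We label the standard basis $e_n$ of $\C^m$ by these indices.

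  Let $\nu$ run through the pairs $(n_\nu,\theta_\nu)$ with $0<\theta_\nu<\pi$ and $\lambda_{n_\nu}(\theta_\nu)=0$. Let $s_\nu=\pm1$ be the direction of the crossing. By Theorem~\ref{thm:random}(ii), we can choose moderate vectors $u_\nu$ which form bases of the spaces $\ker P(\theta_\nu)$ and satisfy $\iprod{f_{u_\nu}}{u_{\nu'}}=s_\nu\delta_{\nu\nu'}$. The functions $F_\nu=f_{u_\nu}-f_{\overline{u_\nu}}$ are real, and
  \begin{equation}\label{eq:biorth}
    \iprod{u_\nu}{F_{\nu'}}=\iprod{\overline{u_\nu}}{F_{\nu'}}=s_\nu\delta_{\nu\nu'} .
  \end{equation}
  Put $v_\nu=v_{u_\nu}-v_{\overline{u_\nu}}$, so that $P(\theta)v_\nu(\theta)=F_\nu$. By~\eqref{eq:solution} and~\eqref{eq:biorth},
  \[
    \iprod{v_\nu(\theta)}{F_{\nu'}}
    =X^0_{\nu\nu'}+\delta_{\nu\nu'}\frac{s_\nu\sin\theta_\nu}{\cos\theta_\nu-\cos\theta}.
  \]
  The matrix $X^0$ is real, moderate and independent of $\theta$. It is symmetric because $P(0)^{-1}$ is self-adjoint.

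  For fixed $n$, the signs $s_\nu$ alternate along the zeros of $\lambda_n$. The corresponding points $\cos\theta_\nu$ are at least $d=\tau^3$ apart. After a change of sign if necessary, the function of Lemma~\ref{lem:rational} for these points has the form
  \[
    R_n(x)=R_n(\infty)+\sum_{n_\nu=n}c_\nu^2\,\frac{s_\nu\sin\theta_\nu}{\cos\theta_\nu-x},
  \]
  with moderate numbers $c_\nu>0$. Define $Fe_n=\sum_{n_\nu=n}c_\nu F_\nu$ and $v^n=\sum_{n_\nu=n}c_\nu v_\nu$. Then there is a moderate real symmetric matrix $X$, independent of $\theta$, with
  \begin{equation}\label{eq:diag}
    P(\theta)v^n(\theta)=Fe_n,\qquad F^*v^n(\theta)=Xe_n+R_n(\cos\theta)e_n .
  \end{equation}
  These identities hold for all complex $\theta$ other than the real zeros of $\lambda_n$.

  \emph{Invertibility.} Consider the strip $|\Im\theta|\le d^4$. Wherever $P(\theta)$ is invertible, the Schur complement $X-F^*P(\theta)^{-1}F$ is diagonal with entries $-R_n(\cos\theta)$. Its inverse has norm at most $3$, so $\mathcal B(\theta)$ is invertible. By Theorem~\ref{thm:random}(i), this covers all non-real $\theta$ in the strip, and the inverse is moderate on the two boundary lines.

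  By periodicity and conjugation, only the points $\theta=\theta_\nu$ remain. Let $\mathcal I$ be the set of $n$ with $\lambda_n(\theta)=0$, and let $(u,y)\in\ker\mathcal B(\theta)$. The first row says that $Fy\perp\ker P(\theta)$. By~\eqref{eq:biorth}, $y_n=0$ for $n\in\mathcal I$. Hence $u=u_0-\sum_{n\notin\mathcal I}y_nv^n(\theta)$ with $u_0\in\ker P(\theta)$. By~\eqref{eq:diag}, the second row becomes
  \[
    F^*u_0=\sum_{n\notin\mathcal I}y_nR_n(\cos\theta)e_n .
  \]
  By~\eqref{eq:biorth}, $F^*$ maps $\ker P(\theta)$ bijectively onto the span of the $e_n$ with $n\in\mathcal I$. So $u_0=0$ and $y=0$. Since $\mathcal B(\theta)$ has index $0$, it is invertible.

  Thus $\mathcal B(\theta)^{-1}$ is holomorphic in the whole strip, and its norm is $2\pi$-periodic. The Maximum Principle carries the moderate bound from the boundary lines to the real axis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
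  Let $P_1(\theta)=h^2\Delta_\theta-1-W_1=P(\theta)-\Pi'$. On $\Ann$ it is the operator $P_1$ of Theorem~\ref{thm:couple}. All estimates below are uniform in $\theta\in\R$.

  We first rewrite Lemma~\ref{lem:border}. Let $\iota$ be the inclusion of $E'\ominus E$ into $L_2(M)$. The operator
  \[
    \begin{pmatrix}P_1(\theta)+\Pi&\iota&F\\ \iota^*&-1&0\\ F^*&0&X\end{pmatrix}
  \]
  has a moderate inverse, since eliminating the second variable gives $\mathcal B(\theta)$. The number of additional variables is at most $0.44\rho^2/h+2\rho^4/h+O(1)$, which is less than $\dim E$. We add uncoupled variables with diagonal entry $1$ until their number is $\dim E$, and we identify the space of additional variables with $E$ by a real isometry.

  Since $P_1\Pi$ is negligible, we may replace $P_1(\theta)+\Pi$ by the direct sum of $P^\perp(\theta)=(1-\Pi)P_1(\theta)|_{E^\perp}$ and the identity on $E$. We eliminate this identity block. The result is an operator
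  \[
    \mathcal B_1(\theta)=\begin{pmatrix}P^\perp(\theta)&F_1\\F_1^*&X_1\end{pmatrix}
    \qquad\text{in }E^\perp\oplus E
  \]
  with a moderate inverse. Here $F_1\colon E\to L_2(\Omega)\cap E^\perp$ and $X_1=X_1^*$ are real, moderate and independent of $\theta$.

  We now realise $\mathcal B_1$ by a potential. Let $K$ be large. Theorem~\ref{thm:couple} gives $V_1$ and $w$ with
  \[
    V_1|_E=F_1+P_1w+O(h^K).
  \]
  We may replace $w$ by $(1-\Pi)w$. Note that $\Pi V_1|_E=O(h^K)$. A second application of Theorem~\ref{thm:couple}, now to a symmetric map from $E$ to $E$, gives $V_2$ with
  \[
    \Pi V_2|_E=X_1+w^*V_1|_E+\Pi V_1w-w^*P_1w+O(h^K).
  \]
  The exponents in the moderate bounds for $V_1$, $w$ and $V_2$ do not depend on $K$. Let $\mu=h^{K/2}$ and $V=\mu V_1+\mu^2V_2$. Define an isomorphism
  \[
    S\colon E^\perp\oplus E\to L_2(M),\qquad S(u,\phi)=u+\mu^{-1}\phi-w\phi .
  \]
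  It preserves the Sobolev space $H^2$. We compute the blocks of $S^*(P_1(\theta)+V)S$, using that $P_1\Pi$ is negligible and that $\mu^{-1}\Pi V_1|_E=O(\mu)$. Up to bounded errors of norm $O(h^{-C}\mu)$, they are
  \begin{align*}
    E^\perp\to E^\perp:&\quad P^\perp(\theta),\\
    E\to E^\perp:&\quad(1-\Pi)(V_1|_E-P_1w),\\
    E\to E:&\quad\Pi V_2|_E-w^*V_1|_E-\Pi V_1w+w^*P_1w .
  \end{align*}
  By the choice of $V_1$ and $V_2$,
  \[
    S^*(P_1(\theta)+V)S=\mathcal B_1(\theta)+O(h^{K/2-C}),
  \]
  with $C$ independent of $K$. We fix $K$ large. Then $P_1(\theta)+V$ is invertible for all real $\theta$, and $\norm V_{C^r}\to0$. So $W=W_1-V$ has the required properties, except that it is only of class $C^r$. Invertibility for all $\theta$ is a $C^0$-open condition, so for each $h$ we can mollify $W$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:generic}, \ref{thm:flat} and~\ref{thm:energy}]
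  Let $g\in\Ell$. We may take the elliptic geodesic as $\Sigma$. Theorem~\ref{thm:geod} gives a conformal metric $g_1$, as $C^r$-close to $g$ as we wish, to which Theorem~\ref{thm:gap} applies. For large $\lambda$, choose $h=L/(2\pi n)$ with $\lambda h^2=1+O(h)$. By~\eqref{eq:floquet}, $\lambda$ is not in the spectrum for the metric $(\lambda h^2)^{-1}(1+W)g_1$. This metric tends to $g_1$ in $C^r$ as $\lambda\to\infty$, which proves Theorem~\ref{thm:energy}.

  Let $\mathcal O_n$ be the set of metrics $g$ with $[n,\infty)\not\subset\spec\Delta_g$. It is open. By Theorem~\ref{thm:energy} it is $C^\infty$-dense in $\Ell$, also within each conformal class. By Lemma~\ref{lem:flat}, the same holds in a $C^2$-neighbourhood of a flat metric. The spectrum is an unbounded, locally finite union of bands. So $\bigcap_n\mathcal O_n$ is exactly the set of metrics with infinitely many gaps. Baire's Theorem now gives Theorems~\ref{thm:generic} and~\ref{thm:flat}.
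\end{proof}

\begin{remark}\label{rem:c1}
  The set $\Ell$ is $C^1$-dense. Indeed, for any smooth metric a shortest loop homotopic to $\Sigma$ is a simple closed geodesic~\cite{fhs}. In Fermi coordinates, the conformal factor $1-k(s)y^2\chi(y/\varrho)$, with a cut-off $\chi$, adds $k(s)$ to the curvature along this geodesic, and it tends to $1$ in $C^1$ as $\varrho\to0$. If the new curvature is a small positive constant, the geodesic is elliptic. The preceding proof therefore shows that, for every $M$ and $\Sigma$, a generic metric of class $C^1$ has infinitely many gaps.
\end{remark}

\section{Conclusions and outlook}

On a $\Z$-periodic surface, a stable closed geodesic between the period cells is generically enough for infinitely many gaps. By Theorem~\ref{thm:flat}, this happens with a fixed period, with injectivity radius bounded below, and with the curvature and any finite number of its derivatives arbitrarily small. So neither curvature bounds nor isoperimetric constants can bound the number of gaps. The gaps can also be placed at will: by Theorem~\ref{thm:energy} and Baire's Theorem, for any sequence $\lambda_n\to\infty$, a generic metric in $\Ell$ has infinitely many of the $\lambda_n$ in gaps.

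Our proof has three limitations. Theorem~\ref{thm:couple} needs dimension two, where a conformal factor has as many degrees of freedom at frequency $1/h$ as there are pairs of waves. Lemma~\ref{lem:border} needs a single period, so that only finitely many Bloch waves have a given energy. Thus we say nothing about generic metrics in higher dimension or with several periods. Finally, genericity is meant in the sense of Baire, and the gaps we construct may be very short. Does almost every smooth metric, in a measure-theoretic sense, still have only finitely many gaps? And what happens in negative curvature, where there are no elliptic geodesics?

\end{document}
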